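\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\s}{\mathbb S}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\tH}{\widetilde H}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}

\begin{document}

\title[The Picard rank conjecture for Hurwitz spaces]
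{Quadratic algebras over $\s_d$ and the Picard rank conjecture for
Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Picard rank conjecture: the Hurwitz space of simply branched
covers of the projective line has torsion Picard group, in every degree and
every genus. We also determine the rational class group of a completion of the
Hurwitz space with numbered sheets. The algebraic input is a family of linear
resolutions indexed by sets of transpositions.
\end{abstract}

\maketitle

\section{Introduction}

For integers $d\ge 2$ and $g\ge 0$, the \emph{Hurwitz space} $H_{d,g}$
parametrizes maps of degree $d$ from a smooth connected projective curve of
genus $g$ to $\PP^1$ with $2g+2d-2$ distinct branch points, up to isomorphisms
of the source and the target.

\medbreak

These spaces are a basic tool in the study of moduli of curves \cite{F},
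\cite{HM}, and their homology governs counting problems over function fields
\cite{EVW}. Their topology is tied to the Nichols algebras of transpositions,
see \cite{ETW}, \cite{KS}, \cite{Ch}, \cite{Ma}.

\medbreak

The \emph{Picard rank conjecture}, see \cite{DE}, \cite{DP}, asserts that
$\Pic(H_{d,g})\otimes\Q=0$. To our knowledge, it had been established in the
following cases:
\begin{itemize}
\item[1.] for $d>2g-2$, by Mochizuki \cite{Mo} and Diaz and Edidin \cite{DE},
\item[2.] for $d\le5$, by Deopurkar and Patel \cite{DP}, the cases $d\le3$ being
older,
\item[3.] for $d>g-1$, by Mullane \cite{Mu},
\item[4.] for $g$ sufficiently large in terms of $d$, by Landesman and Levy
\cite{LL}.
\end{itemize}

\smallbreak

Here we prove it in general. Let $\tH_{d,g}$ be the space of connected simply
branched covers of degree $d$ and genus $g$ of a fixed $\PP^1$ that are
unramified over $\infty$, with the points over $\infty$ numbered. Let $Z_{d,g}$
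be the normalization of $\Sym^{2g+2d-2}(\C)$ in $\tH_{d,g}$. Our result is that,
for all $d\ge2$ and $g\ge0$,
\begin{itemize}
\item the smooth locus of $Z_{d,g}$ has no rational cohomology in degree one,
and its rational cohomology in degree two is spanned by the divisors contained
in $Z_{d,g}\setminus\tH_{d,g}$,
\item $\Pic(\tH_{d,g})\otimes\Q=0$ and $\Pic(H_{d,g})\otimes\Q=0$.
\end{itemize}
None of the results 1--4 is used in the proof.

\medbreak

The argument has parallels with the work of Garc\'\i a Iglesias and Mombelli \cite{GM}
on module categories over pointed Hopf algebras. They attach a subalgebra of a
quadratic algebra to each set $Y$ of transpositions, and analyze it by splitting
off one transposition at a time. They then recover each comodule algebra from
its degeneration and a compatible family of scalars. Our first step is similar, but
on the Koszul dual side. It gives a vanishing theorem which allows us to
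degenerate covers without losing divisor classes. A divisor class is then also
determined by a compatible family of scalars, and such families can be
classified by hand.

Two ideas are borrowed. Bar complexes are related to configurations of
real points as in \cite{ETW}, \cite{KS}, \cite{B}, and the induction by
restriction to the boundary follows Arbarello and Cornalba \cite{AC}.

\medbreak

Section \ref{sec:algebra} constructs the linear resolutions. In Section
\ref{sec:covers} we introduce completed spaces of covers with marked pairs of
points and prove the vanishing theorem. In Section \ref{sec:restriction} we show
that a class of degree two is detected at points where six branch points
collide. Section \ref{sec:main} classifies the resulting families of scalars and
contains the main theorem. Two local verifications are postponed to the Appendix.

\section{Preliminaries and notation}

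Varieties are defined over $\C$, and cohomology has rational coefficients.

\subsection{Transpositions}

Let $X$ be the set of transpositions of $\s_d$. We identify it with the set of
two-element subsets of $\{1,\dots,d\}$. Cycles of a permutation, including its
fixed points, are often regarded as subsets. For $w\in\s_d$, let $\ell(w)$ be $d$
minus the number of cycles of $w$, and let $\s_w$ be the group of permutations
that preserve each cycle of $w$.

Multiplication by $(i\,j)$ splits a cycle if $i$ and $j$ lie in the same cycle,
and merges two cycles otherwise. Hence, if $\ell(vw)=\ell(v)+\ell(w)$, every
cycle of $v$ or of $w$ is contained in a cycle of $vw$.

The braid group acts on $X^m$ by the moves $(a,b)\mapsto(aba,a)$ on adjacent
entries. The \emph{blocks} of a tuple are the orbits of the group that it
generates. This group is the product of the symmetric groups of the blocks. A
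tuple in $X^m$ is \emph{reduced} if its product $w$ satisfies $\ell(w)=m$. The
following theorem goes back to Clebsch when the product is $1$.

\begin{teo}[\cite{Kl}]\label{teo:clebsch}
The braid group is transitive on the tuples in $X^m$ that generate $\s_d$ and
have a given product.\qed
\end{teo}

\begin{lema}\label{lem:tuples}
\begin{itemize}
\item[(a)] The reduced tuples with product $w$ form one braid orbit, and each of
them generates $\s_w$.
\item[(b)] A tuple that is not reduced is equivalent to one of the form
$(a,a,\dots)$. A tuple with product $1$ is equivalent to one of the form
$(a_1,a_1,\dots,a_r,a_r)$.
\end{itemize}
\end{lema}

\begin{proof}
(a) The blocks of such a tuple are the cycles of $w$. Apply Theorem
\ref{teo:clebsch} to each block.

(b) Let $(a_1,\dots,a_r)$ be the shortest initial segment that is not reduced.
Then $a_r$ splits a cycle of $a_1\cdots a_{r-1}$, so this product has a reduced
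factorization ending in $a_r$. By (a) we may assume $a_{r-1}=a_r$, and this pair
can be moved to the front. The last assertion follows by induction.
\end{proof}

\subsection{Normal varieties}

Let $Z$ be a normal variety of dimension $N$, with intersection complex $\IC_Z$.
It is \emph{rationally smooth} if $\IC_Z=\Q_Z[N]$. For $p\le2$ we set
$$h^p(Z)=H^p(Z^{\sm}),$$
and we use the same notation for analytic open subsets and for disjoint unions.
We need the following standard facts, see \cite{BBD}, \cite{S}.

\begin{itemize}
\item[(N1)] If $Z$ is the image of a smooth irreducible variety under a finite
map $f$, then it is rationally smooth. Indeed, the trace makes $\Q_Z$ a summand
of $f_*\Q$.

\item[(N2)] We have $h^p(Z)=H^p(V)$ for every rationally smooth open set $V$
whose complement has codimension at least $2$. The map $\IH^p(Z)\to h^p(Z)$ is
injective. It is bijective if $Z$ is rationally smooth outside a closed subset of
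codimension at least $3$.

\item[(N3)] Let $V\subset Z$ be a dense Zariski open set. Then
$h^1(Z)\to h^1(V)$ is injective, and the kernel of $h^2(Z)\to h^2(V)$ is spanned
by the prime divisors outside $V$. If $h^1(Z)=0$, then
$\Cl(Z)\otimes\Q\to h^2(Z)$ is injective, since a smooth compactification of
$Z^{\sm}$ then has $\Pic^0=0$.

\item[(N4)] Pure Hodge modules are semisimple, and $\IC_Z$ is pure of weight $N$.
The functors $f^*$ and $f_!$ do not raise weights, and $f_*$ does not lower them.
In particular, if a mixed Hodge module has weights $\le w$, its stalks in degree
$q$ have weights $\le w+q$.

\item[(N5)] Suppose that $Z$ is affine and that $\C^\times$ contracts it to a
point. For an equivariant constructible complex $F$, the stalk and the costalk at
that point are $H^*(Z,F)$ and $H_c^*(Z,F)$, respectively.
\end{itemize}

Recall also that a perverse sheaf whose support has dimension $e$ has no
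hypercohomology in degrees below $-e$.

\section{Quadratic algebras attached to sets of transpositions}\label{sec:algebra}

Let $A$ be the graded $\Q$-algebra with basis $\{e_w\}_{w\in\s_d}$, where
$\deg e_w=\ell(w)$ and
$$e_ve_w=\begin{cases}e_{vw},&\text{if }\ell(vw)=\ell(v)+\ell(w),\\
0,&\text{otherwise.}\end{cases}$$
For $a=(i\,j)$, the ideal $Ae_a=e_aA$ is spanned by the $e_w$ such that $i$ and
$j$ lie in the same cycle of $w$.

\subsection{The quotients $A_Y$}

Regard a subset $Y\subseteq X$ as a graph on $\{1,\dots,d\}$, and set
$$A_Y=A/(e_a: a\notin Y).$$
A basis of $A_Y$ is given by the $e_w$ such that every cycle of $w$ is a clique
of $Y$. Thus $A_X=A$ and $A_\emptyset=\Q$.

\begin{defi}
The graph $Y$ is \emph{chordal} if its vertices can be ordered so that the later
neighbours of each vertex form a clique.
\end{defi}

\begin{teo}\label{teo:linear}
If $Y$ is chordal, then $\Tor^A_p(\Q,A_Y)$ is concentrated in degree $p$, for
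every $p$.
\end{teo}

\begin{proof}
We use induction on $p$ and, for fixed $p$, descending induction on $|Y|$. The
cases $p=0$ and $Y=X$ are clear.

Let $Y\ne X$ and fix an order as in the definition. Let $i$ be the last vertex
that is not adjacent to all later vertices, and let $j$ be a later vertex not
adjacent to $i$. The vertices after $i$ form a clique. Hence
$Y'=Y\cup\{a\}$, where $a=(i\,j)$, is chordal for the same order.

Let $L$ be the set of common neighbours of $i$ and $j$ in $Y$. No element of $L$
precedes $i$, since $i$ and $j$ are not adjacent in $Y$. So $L$ is a clique. Let
$Y''$ be the graph that agrees with $Y$ away from $i$ and $j$, and in which each
of $i,j$ has exactly $L$ as its set of neighbours. Putting $i$ and $j$ first
shows that $Y''$ is chordal.

The product $e_we_a$ is non-zero in $A_{Y'}$ exactly when $i$ and $j$ lie in
different cycles of $w$, these two cycles are contained in $L\cup\{i,j\}$, and
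the other cycles are cliques of $Y$. This says that all cycles of $w$ are cliques
of $Y''$. Right multiplication by $e_a$ therefore gives an exact sequence of
graded left modules
$$0\longrightarrow A_{Y''}(-1)\longrightarrow A_{Y'}\longrightarrow
A_Y\longrightarrow0.$$
In degree $m$ we obtain an exact sequence
$$\Tor_p^A(\Q,A_{Y'})_m\longrightarrow\Tor_p^A(\Q,A_Y)_m\longrightarrow
\Tor_{p-1}^A(\Q,A_{Y''})_{m-1}.$$
For $m\ne p$ its outer terms vanish by induction.
\end{proof}

\begin{rmk}
The quadratic dual of $A$ is obtained from the algebra
$\widehat{\mathfrak B}_2(X,-1)$ of \cite{GM} by omitting the relations $x_a^2=0$.
The quotients $A_Y$ are the dual counterparts of the coideal subalgebras
$\mathcal K_Y$ studied there. The case $Y=\emptyset$ of Theorem \ref{teo:linear}
says that $A$ is Koszul, which is known \cite{V}, \cite{B}. The form of the
induction is that of a Koszul filtration \cite{CTV}.
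\end{rmk}

\subsection{A bimodule of pairs}

Let $M$ have a basis $e_{w,o}$ of degree $\ell(w)$, where $w\in\s_d$ and $o$ is
an orbit of $\s_w$ on $X$. It is an $A$-bimodule, with
$$e_v\,e_{w,o}=e_{vw,\,\s_{vw}o},\qquad e_{w,o}\,e_v=e_{wv,\,\s_{wv}o}$$
when the lengths add, and with product zero otherwise.

\begin{prop}\label{pro:bimodule}
The $p$-th homology of $\Q\otimes^{\mathbf L}_AM\otimes^{\mathbf L}_A\Q$ is
concentrated in degree $p$.
\end{prop}

\begin{proof}
The statement holds with $A_Y$ in place of $M$ when $Y$ is chordal. Indeed, the
right $A$-module $\Tor_q^A(\Q,A_Y)$ is concentrated in degree $q$, so it is a sum
of trivial modules. By the case $Y=\emptyset$ of Theorem \ref{teo:linear}, the
term $\Tor_{p-q}^A(\Tor_q^A(\Q,A_Y),\Q)$ of the usual spectral sequence is then
concentrated in degree $p$.

Order the pairs $\{i<j\}$ lexicographically. For each pair $\pi$, the $e_{w,o}$
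with $\min o\le\pi$ span a sub-bimodule of $M$. The pair $\pi=\{i<j\}$ is minimal
in its $\s_w$-orbit exactly when the cycle of $i$ contains no $l<i$, and the
cycle of $j$ contains no $l<j$ other than $i$. So the subquotient of $M$ indexed
by $\pi$ is the bimodule $A_Y$, where
$$X\setminus Y=\{(l\,i):l<i\}\cup\{(l\,j):l<j,\ l\ne i\}.$$
This graph is chordal for any order that begins with $j,i$.
\end{proof}

\section{Spaces of covers of the line}\label{sec:covers}

\subsection{Covers with marked pairs}

A point of $\Sym^m(\C)\times\C^k$ consists of $m$ \emph{branch points} and $k$
\emph{marked points}. Over the open set where all of them are distinct there is a
finite \'etale cover $\Hur_{m,k}$, which parametrizes
\begin{itemize}
\item a cover of degree $d$ of the $t$-line $\C$, possibly disconnected, simply
branched at the branch points,
\item a numbering of its sheets over the region $\operatorname{Re}t\gg0$,
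\item a two-element subset of the fibre over each marked point.
\end{itemize}
Let $N_{m,k}$ be the normalization of $\Sym^m(\C)\times\C^k$ in $\Hur_{m,k}$.

Each component $Z$ of $N_{m,k}$ determines a braid orbit in $X^m$. We say that
$Z$ is \emph{unramified at infinity} if the tuples in this orbit have product
$1$. There is a unique point of $Z$ over the origin, its \emph{vertex}. A finite
cover of the group of scalings acts on $Z$ and contracts it to the vertex.
Translations give $Z\simeq\C\times Z^\circ$, where $Z^\circ$ is the cone lying
over the configurations with sum zero.

\medbreak

Let $z\in N_{m,k}$ lie over a configuration with $m_i$ branch points and $k_i$
marked points at $t_i$, where $t_1,\dots,t_r$ are distinct. Choose small discs
around the $t_i$, and disjoint paths from them to the region
$\operatorname{Re}t\gg0$. Restriction of covers to the discs identifies a
neighbourhood of $z$ with a neighbourhood of the vertex in
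\begin{equation}\label{eqn:local}
Z_1\times\dots\times Z_r\simeq\C^r\times Z_1^\circ\times\dots\times Z_r^\circ,
\end{equation}
for certain components $Z_i$ of $N_{m_i,k_i}$. We call these the \emph{clusters}
of $z$.

The \emph{weight} of a cluster is $m_i+2k_i$, and its \emph{monodromy} is the
product of any of its tuples. A cluster is \emph{reduced} if its tuples are. It
is a \emph{node} if $k_i=0$ and its tuple is $(a,a)$. In that case
$Z_i=\Sym^2(\C)$, and the two sheets involved form the family $y^2=q(t)$, with
$q$ monic of degree $2$.

\medbreak

Replacing the last marked point and its pair $a$ by the node $(a,a)$ defines a
map on $\Hur_{m-2,k+1}$. By normality it extends to a finite map
$$\nu:N_{m-2,k+1}\longrightarrow N_{m,k}.$$
This map is birational onto its image, and it preserves the weights and
monodromies of the clusters.

For $a\in X$ there is also a continuous \emph{far section}
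$N_{m,k}\to N_{m,k+1}$. It adds a marked point with pair $a$ at
$1+\max_i|t_i|$. Near its image, $N_{m,k+1}$ is locally isomorphic to
$N_{m,k}\times\C$.

\subsection{The locus of smooth covers}

Let $U_{m,k}\subseteq N_{m,k}$ be the set of points all of whose clusters are
reduced. By Lemma \ref{lem:tuples} (b), its complement is the image of $\nu$.
Thus $U_{m,k}$ is open, and its complement is a divisor with normalization $\nu$.
The next lemma is proved in the Appendix.

\begin{lema}\label{lem:smooth}
Let $k\le1$. Then $N_{m,k}$ is rationally smooth along $U_{m,k}$, and also
outside a closed subset of codimension at least $4$.
\end{lema}

\begin{teo}\label{teo:vanishing}
If $k\le1$ and $m+k\ge1$, then $H^q_c(U_{m,k})=0$ for $q\le m+k$.
\end{teo}

\begin{proof}
Let $U^{\R}_{m,k}$ be the locus where all the points are real. Extend the
numbering of the sheets to the upper half plane. By Lemma \ref{lem:tuples} (a), a
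reduced cluster without marked point is determined by its monodromy $w\ne1$, and
it has $\ell(w)$ branch points. A reduced cluster with a marked point is
determined by its monodromy $w$, possibly $1$, together with an orbit of $\s_w$
on $X$. This is because moving the marked point inside the disc changes its pair
by an arbitrary element of $\s_w$.

Hence $U^{\R}_{m,k}$ is a union of open cells $\{t_1<\dots<t_r\}$, indexed by
sequences of $r$ such data. The faces of codimension one of a cell arise when two
adjacent clusters collide. Such a face lies in $U_{m,k}$ exactly when the lengths
of the two monodromies add. The new cluster is then given by the product in $A$,
or by the action of $A$ on $M$.

For $k=0$, the cellular Borel--Moore complex is therefore the part of degree $m$
of the reduced bar complex of $A$, a cell of dimension $r$ having homological
degree $r$. For $k=1$ it is the part of degree $m$ of the bar complex computing
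$\Q\otimes_A^{\mathbf L}M\otimes_A^{\mathbf L}\Q$, a cell of dimension $r$ having
homological degree $r-1$. Theorem \ref{teo:linear} and Proposition
\ref{pro:bimodule} give
\begin{equation}\label{eqn:real}
H^q_c(U^{\R}_{m,k})=0\qquad\text{for }q\ne m+k.
\end{equation}

Now stratify $U_{m,k}$ according to the distribution of the points among
horizontal lines. Suppose that $r\ge1$ lines are occupied, and cut the plane into
$r$ horizontal strips containing one line each. Every strip inherits a numbering
of the sheets, and numbered covers of the strips glue uniquely. So the stratum is
homeomorphic to
$$\R^r\times U^{\R}_{m_1,k_1}\times\dots\times U^{\R}_{m_r,k_r},\qquad
\textstyle\sum m_i=m,\quad\sum k_i=k.$$
By \eqref{eqn:real}, its compactly supported cohomology lies in degree $r+m+k$.
The theorem follows.
\end{proof}

The case $k=0$ is essentially contained in \cite{B}. The induction in the next
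section needs $k=1$ as well.

\begin{cor}\label{cor:perverse}
Let $k\le1$, and let $j:U_{m,k}\to N_{m,k}$ be the inclusion. Then $j_!\Q[m+k]$
is a perverse sheaf.
\end{cor}

\begin{proof}
The support condition is clear. A point with $r$ clusters lies in a stratum of
dimension $r$ with normal slice $\prod Z_i^\circ$, by \eqref{eqn:local}. Put
$U_i^\circ=Z_i^\circ\cap U_{m_i,k_i}$. By (N5), the costalk at the vertex of the
slice is $\bigl(\bigotimes H^*_c(U_i^\circ)\bigr)[m+k]$. Theorem
\ref{teo:vanishing}, applied to $\C\times U_i^\circ$, gives
$H^q_c(U_i^\circ)=0$ for $q<\dim Z_i^\circ$. These dimensions add up to $m+k-r$.
So the costalk lies in degrees $\ge-r$, which is the cosupport condition.
\end{proof}

\section{Restriction to nodal covers}\label{sec:restriction}

In this section $p\in\{1,2\}$. By Lemma \ref{lem:smooth} and (N2), classes in
$h^p(N_{m,k})$ can be pulled back along $\nu$ when $k\le1$. They can always be
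pulled back along far sections, since these preserve smooth loci.

\subsection{At most one marked point}

\begin{teo}\label{teo:lefschetz}
Let $k\le1$, and let $Z$ be a component of $N_{m,k}$ whose vertex is not in
$U_{m,k}$. Then $h^p(Z)$ is pure of weight $p$, and
$\nu^*:h^p(Z)\to h^p(\nu^{-1}Z)$ is injective.
\end{teo}

\begin{proof}
Put $N=m+k$, $U=Z\cap U_{m,k}$ and $\partial Z=Z\setminus U$. By Lemma
\ref{lem:smooth} and (N2), $h^p(Z)=H^{p-N}(Z,\IC_Z)$. This group has weights
$\ge p$ by (N4). By (N5) it is also a stalk of $\IC_Z$, so it is pure of weight
$p$.

Since $U$ is rationally smooth, Corollary \ref{cor:perverse} gives an exact
sequence of mixed Hodge modules
$$0\longrightarrow K\longrightarrow j_!\Q_U[N]\longrightarrow\IC_Z
\longrightarrow0.$$
The middle term has weights $\le N$ and has no non-zero quotient supported on
$\partial Z$. Hence $K$ has weights $\le N-1$. All subquotients of the middle
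term are equivariant, so (N5) applies to them. The middle term has zero stalk at
the vertex, and therefore
$$h^p(Z)\simeq H^{p+1-N}(Z,K).$$
By (N4) and (N5), the group $H^{p+1-N}(Z,W_{N-2}K)$ has weights $\le p-1$. Purity
now yields an injection
\begin{equation}\label{eqn:injection}
h^p(Z)\hookrightarrow H^{p+1-N}(Z,\Gr^W_{N-1}K).
\end{equation}

On the rationally smooth locus $V$ of $Z$ we have $K=\Q_{\partial Z}[N-1]$. This
has no non-zero map to a perverse sheaf $G$ with support of smaller dimension,
because $H^{1-N}(V,G)=0$. By semisimplicity,
$$\Gr^W_{N-1}K=\IC_{\partial Z}\oplus K',$$
where $K'$ is supported on $Z\setminus V$. This set has dimension at most $N-4$,
and $p+1-N<4-N$. So $K'$ does not contribute to \eqref{eqn:injection}.

We obtain injections
$$h^p(Z)\hookrightarrow\IH^p(\partial Z)=\IH^p(\nu^{-1}Z)\hookrightarrow
h^p(\nu^{-1}Z).$$
Over $V$ they are induced by the natural map $\Q_Z\to\Q_{\partial Z}$, so their
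composition is $\nu^*$.
\end{proof}

\subsection{Two marked points}

\begin{defi}
A point of $N_{m,k}$ is \emph{special} if one of its clusters has weight $6$, the
others have weight at most $2$, and every cluster of even weight has trivial
monodromy. A class in $h^2(Z)$ is \emph{negligible} if it restricts to zero on a
neighbourhood of each special point of $Z$. By convention, every class in
$h^1(Z)$ is negligible.
\end{defi}

The map $\nu$ and the far sections take special points to special points. So the
pull-backs considered above preserve negligible classes.

\begin{prop}\label{pro:two}
Let $Z$ be a component of $N_{m,2}$ that is unramified at infinity, and let
$\alpha\in h^p(Z)$ be negligible. If $\alpha$ pulls back to zero along all far
sections, for either marked point, then $\alpha=0$.
\end{prop}

\begin{proof}
Forgetting one or both marked points maps $Z$ onto components
$Z_1,Z_2\subseteq N_{m,1}$ and $B\subseteq N_{m,0}$. Let $G\subseteq\s_d$ be the
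group generated by the tuples of $B$. Each $Z_i$ corresponds to an orbit
$\Omega_i$ of $G$ on $X$. The general fibre of $Z_i\to B$ is the connected smooth
affine curve $E_i\to\C$ whose sheets are indexed by $\Omega_i$.

Let $B'\subseteq B$ be the open set where every cluster is a simple branch point
or a node. It is \'etale over $\Sym^m(\C)$. We denote preimages of $B'$ by a
prime. Near a node $(a,a)$, each $2$-cycle of $a$ on $\Omega_i$ contributes a
copy of $y^2=q(t)$ to $Z_i'$, and each fixed point contributes an unramified
sheet. Thus $f_i:Z_i'\to B'$ is a family of connected nodal affine curves with
smooth total space, and it is trivial near $t=\infty$.

The fibre product $Z_1'\times_{B'}Z_2'$ is singular exactly where both points are
singular points of their fibres and lie over the same cluster. There it is the
product of a smooth space and the cone $u_1v_1=u_2v_2$. It is therefore normal,
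so it equals $Z'$, and its singular points are special. The link of this cone is
$S^2\times S^3$, which is simply connected. Since $\alpha$ is negligible, the
Leray spectral sequence of $(Z')^{\sm}\subset Z'$ shows that $\alpha$ extends to
a class $\alpha'\in H^p(Z')$.

Put $R_i=R^1f_{i*}\Q$. A far section $B'\to Z_i'$ gives a splitting
$Rf_{i*}\Q=\Q\oplus R_i[-1]$. Base change and the K\"unneth formula hold because
the families are trivial near infinity. Hence
$$H^p(Z')=H^p(B')\oplus H^{p-1}(B',R_1)\oplus H^{p-1}(B',R_2)\oplus
H^{p-2}(B',R_1\otimes R_2).$$
The first three summands are detected by the induced sections $Z_i'\to Z'$. These
are homotopic within $(Z')^{\sm}$ to far sections, by sliding the added point
along the real axis. So $\alpha'$ lies in the last summand.

\begin{claim}
$H^0(B',R_1\otimes R_2)=0$.
\end{claim}

A stalk of $R_i$ embeds into a nearby general stalk as the annihilator of the
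vanishing cycles. So it suffices to show that the span $S$ of all vanishing
cycles of $f_1$, transported along all paths, is the whole of $H_1(E_1)$.

By Lemma \ref{lem:tuples} (b), some point of $B'$ has only nodes as clusters. The
fibre over it is a nodal union of affine lines. The corresponding vanishing
cycles cut $E_1$ into surfaces of genus zero, each containing exactly one
puncture. Hence $S$ contains the loops around the punctures, and its image
$\overline S$ in the homology of the compactified curve $\overline E_1$ contains
a Lagrangian subspace. In particular $\overline S^\perp\subseteq\overline S$.

The monodromy representation on $H_1(\overline E_1)$ is semisimple
\cite[4.2.6]{De}, so $\overline S^\perp$ has an invariant complement $S'$. Let
$\mu$ be the monodromy around a branch of the nodal divisor, with vanishing cycles
$\delta_l$. Then
$$(\mu-1)x=\pm\sum_l\langle x,\delta_l\rangle\,\delta_l.$$
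Pairing with $x$ shows that the kernel of $\mu-1$ is the orthogonal of the
$\delta_l$, so its image is their span. As $\mu-1$ kills $\overline S^\perp$, this
image lies in $S'$. Therefore $\overline S^\perp\subseteq\overline S\subseteq S'$,
which forces $\overline S^\perp=0$. This proves the claim.

\medbreak

We conclude that $\alpha$ vanishes on $Z'$. By (N3) it is a combination of prime
divisors in $Z\setminus Z'$. The fibres of $f:Z\to B$ are finite over $\C^2$, so
each of these divisors dominates a prime divisor $\Theta\subseteq B\setminus B'$.

A general point of $\Theta$ has one cluster $(a,b)$ with $a\ne b$, and its other
clusters are simple branch points. The total product is $1$, so the group
generated by the other transpositions contains $ab$. Being the product of the
symmetric groups of its blocks, it contains $a$ and $b$, and so it equals $G$. It
is thus transitive on $\Omega_1$ and on $\Omega_2$. It follows that the fibre of
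$f$ over this point has only one component of dimension $2$, and that only one
prime divisor lies over $\Theta$.

Hence $\alpha=f^*\beta$ for some $\beta\in h^2(B)$. Pulling back along far
sections $B\to Z_1\to Z$ gives $\beta=0$.
\end{proof}

\begin{teo}\label{teo:detection}
Let $k\le2$, and let $Z$ be a component of $N_{m,k}$ that is unramified at
infinity. Then $h^1(Z)=0$, and every negligible class in $h^2(Z)$ is zero.
\end{teo}

\begin{proof}
We use induction on $m+k$. If $m=0$, then $Z=\C^k$. If $m>0$, the tuples of $Z$
are not reduced, so the vertex is not in $U_{m,k}$. For $k\le1$, Theorem
\ref{teo:lefschetz} reduces the statement to components of $N_{m-2,k+1}$. For
$k=2$, Proposition \ref{pro:two} reduces it to components of $N_{m,1}$. All these
components are unramified at infinity.
\end{proof}

\section{Divisor classes on Hurwitz spaces}\label{sec:main}

Put $n=2g+2d-2$. By Theorem \ref{teo:clebsch}, the variety $Z_{d,g}$ is a single
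component of $N_{n,0}$.

A \emph{piece} is a pair $P=(I,h)$, where
$\emptyset\ne I\subseteq\{1,\dots,d\}$ and $h=h_P\ge0$, with $h=0$ if $|I|=1$. It
records the sheets and the genus of a connected cover unramified at infinity. We
write $P^\pm=(I,h\pm1)$, and $(I,h)+(J,h')=(I\cup J,h+h')$ for disjoint $I,J$.

The general point of a divisor in $Z_{d,g}\setminus\tH_{d,g}$ has one cluster
$(a,b)$ with two branch points. Let $T$, $D$ and $\Delta$ be the reduced divisors
where $ab$ has order $3$, $2$ and $1$, respectively. By Theorem
\ref{teo:clebsch}, the components of $\Delta$ are
\begin{itemize}
\item $\Delta_0$, for $g\ge1$, where deleting the node leaves a connected cover,
\item $\Delta_{P,Q}=\Delta_{Q,P}$, where it leaves two pieces with
$P+Q=(\{1,\dots,d\},g)$.
\end{itemize}
When $P=(I,0)$ we abbreviate $\Delta_{P,Q}$ to $\Delta_I$, and we write
$\Delta_i$ and $\Delta_{ij}$ for $I=\{i\}$ and $I=\{i,j\}$.

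\subsection{Covers of small genus}

\begin{lema}\label{lem:small}
If $g\le2$ and $d\ge3$, then $h^2(Z_{d,g})$ is spanned by the components of
$\Delta$.
\end{lema}

\begin{proof}
The open set $U=Z_{d,g}\setminus\Delta$ parametrizes smooth pointed curves
$(C,p_1,\dots,p_d)$ with a function $t$ whose polar divisor is $\sum p_i$. As
$d>2g-2$, it is open in a vector bundle over the stack $\mathcal M_{g,d}$. So
$W_2H^2(U)$ is a quotient of $W_2H^2(\mathcal M_{g,d})$.

For $g\le2$, the group $H^2(\overline{\mathcal M}_{g,d})$ is spanned by boundary
classes and the cotangent classes $\psi_i$ \cite[Theorem 2.2]{AC}. On $U$ the
$\psi_i$ vanish, since $1/t$ is a coordinate at $p_i$. Hence $W_2H^2(U)=0$. By
Theorem \ref{teo:lefschetz}, $h^2(Z_{d,g})$ is pure of weight $2$, so it
restricts to zero on $U$. Now apply (N3).
\end{proof}

\begin{lema}\label{lem:theta}
On $Z_{4,0}$ and on $Z_{3,1}$, the class $\theta$ of $\Delta_i$ does not depend on
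$i$, and it is a basis of $h^2$. On $Z_{4,0}$ we have $\Delta_{ij}=-\theta$ and
$D\ne0$. On $Z_{3,1}$ we have $\Delta_0=-12\,\theta$.
\end{lema}

\begin{proof}
Near a general point of $\Delta$, the family of curves has local equation $uv=s$,
where $s$ is an equation of $\Delta$.

In genus $0$, evaluate the canonical bidifferential $dx\,dy/(x-y)^2$ at
$(p_i,p_j)$ in the coordinates $1/t$. This gives a unit outside $\Delta$. The
substitution $x=u$, $y=s/v$ shows that it has a simple zero along a component of
$\Delta$ that separates $i$ from $j$. It is a unit along the other components.
Thus on $Z_{4,0}$,
$$\Delta_i+\Delta_j+\Delta_{ik}+\Delta_{il}=0,\qquad\{i,j,k,l\}=\{1,2,3,4\}.$$
Comparing this with the relation for $(k,l)$ gives
$\Delta_i+\Delta_j=\Delta_k+\Delta_l$, so all the $\Delta_i$ are equal. Any two
of $\Delta_{12},\Delta_{13},\Delta_{14}$ then add up to $-2\theta$, so each equals
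$-\theta$.

In genus $1$, let $\omega$ be a local generator of the Hodge bundle. Let $r_i$ be
its value at $p_i$ in the coordinate $1/t$, and let $\delta(C,\omega)$ be the
modular discriminant. The function $r_i^{12}\delta(C,\omega)$ does not depend on
$\omega$ and is a unit outside $\Delta$. The factor $\delta$ vanishes only along
$\Delta_0$, to first order. The factor $r_i$ vanishes only when $p_i$ lies on a
rational tail, also to first order, since $du=-s\,dv/v^2$. Hence
$\Delta_0+12\Delta_i=0$ on $Z_{3,1}$.

By Lemma \ref{lem:small}, $\theta$ spans $h^2$ in both cases. The classes $\theta$
and $D$ are shown to be non-zero in Proposition \ref{pro:nonzero}.
\end{proof}

\subsection{Compatible families of scalars}

A \emph{type} of \emph{shape} $(r,\gamma)$ is a commutative monomial
$\tau=P_1^{r_1}\cdots P_s^{r_s}$ in pieces $P_i=(I_i,h_i)$, where the $I_i$ form a
partition of $\{1,\dots,d\}$ and
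$$1\le r_i\le|I_i|,\qquad\sum r_i=r,\qquad\gamma+\sum(h_i+r_i-1)=g.$$
We say that $\tau$ has $r$ \emph{legs}, of which $r_i$ lie on $P_i$. A type is
\emph{basic} if its shape is $(3,1)$ or $(4,0)$.

A point of $Z_{d,g}$ has type $\tau$ if it satisfies two conditions.
\begin{itemize}
\item One of its clusters is a copy of $Z_{r,\gamma}$ on $r$ of the sheets, and
the others are simple branch points.
\item Deleting that cluster leaves a cover with components $P_1,\dots,P_s$, and
$r_i$ of the $r$ sheets belong to $P_i$.
\end{itemize}
The points of type $\tau$ form a non-empty connected set. This follows from
Theorem \ref{teo:clebsch}, applied to each piece, and from the transitivity of
$\prod\s_{I_i}$ on the choices of the $r$ sheets.

Choose two legs of $\tau$, called $1$ and $2$. Let $\tau^{12}$ be obtained by
replacing their pieces $P,Q$ by $P+Q$, or their common piece $P$ by $P^+$, keeping
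all legs. Let $\tau_{12}$ be obtained in the same way, followed by identifying
these two legs. The shapes are $(r,\gamma-1)$ and $(r-1,\gamma)$, respectively.
Geometrically, two branch points that join the sheets $1$ and $2$ move out of the
cluster.

\begin{defi}\label{def:compatible}
A family of rational numbers $\xi(\tau)$, indexed by the basic types, is
\emph{compatible} if the following hold.
\begin{itemize}
\item[(C0)] For $\tau$ of shape $(5,0)$ and every numbering of its legs,
$$\xi(\tau_{12})+\xi(\tau_{34})=\xi(\tau_{13})+\xi(\tau_{24}).$$
\item[(C1)] For $\tau$ of shape $(4,1)$, the sum $\xi(\tau^{12})+\xi(\tau_{34})$
does not depend on the numbering of the legs.
\end{itemize}
\end{defi}

Condition (C0) has the form of Keel's relation on $\overline{\mathcal M}_{0,5}$
\cite{Ke}.

\medbreak

Let $\alpha\in h^2(Z_{d,g})$. By \eqref{eqn:local}, its restriction to a
neighbourhood of a point of type $\tau$ is a class in $h^2(Z_{r,\gamma})$. If
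$\tau$ is basic, we write this class as $\xi_\alpha(\tau)\,\theta$. The
coefficient depends only on $\tau$, because $\theta$ does not depend on the
numbering of the sheets and the points of type $\tau$ form a connected set.

\begin{prop}\label{pro:family}
The family $\xi_\alpha$ is compatible, and it determines $\alpha$.
\end{prop}

\begin{proof}
Let $\tau$ have shape $(5,0)$ or $(4,1)$. By Lemma \ref{lem:small}, the
restriction of $\alpha$ to $Z_{5,0}$ or $Z_{4,1}$ has the form
$\sum b_i\Delta_i+\sum b_{ij}\Delta_{ij}+b_0\Delta_0$, the last term being absent
in genus $0$. Restrict it further to nearby points of basic type. A divisor
restricts to the sum of its local branches, whose classes are given by Lemma
\ref{lem:theta}.

For shape $(5,0)$ we find
$$\xi_\alpha(\tau_{12})=b_{12}+b_3+b_4+b_5-b_{34}-b_{35}-b_{45}.$$
Hence
$\xi_\alpha(\tau_{12})+\xi_\alpha(\tau_{34})=2b_5+\sum_{i\le4}(b_i-b_{i5})$, which
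gives (C0).

For shape $(4,1)$, the divisor $\Delta_0$ has four branches at a point of type
$\tau^{12}$, with classes $\theta,\theta,-\theta,-\theta$. Thus
$$\xi_\alpha(\tau^{12})=b_3+b_4-b_{34},\qquad
\xi_\alpha(\tau_{34})=b_1+b_2+b_{34}-12\,b_0.$$
The sum is symmetric in the legs, which gives (C1).

Now suppose that $\xi_\alpha=0$, and let $z\in Z_{d,g}$ be special. Its nodes
contribute smooth factors to \eqref{eqn:local}, so we may smooth them without
changing the local class of $\alpha$. The cluster of weight $6$ is the product of
the spaces attached to its blocks, and each block has an even number of branch
points. A block with at most four branch points gives a rationally smooth factor,
as shown in the Appendix, and a block with two sheets gives an affine space. So
either $z$ is a rationally smooth point, or it has a basic type. In both cases
$\alpha$ vanishes near $z$. By Theorem \ref{teo:detection}, $\alpha=0$.
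\end{proof}

\begin{prop}\label{pro:classification}
Let $d\ge4$ and $g\ge3$. The families attached to $\Delta$, $D$ and the
$\Delta_{P,Q}$ form a basis of the space of compatible families.
\end{prop}

\begin{proof}
Put $E=(\{1,\dots,d\},g-3)$. The basic types with one piece are $E^3$ and $E^4$.
Lemma \ref{lem:theta} gives
$$\xi_\Delta(E^3)=3-12=-9,\qquad\xi_D(E^3)=0,\qquad\xi_D(E^4)\ne0.$$
The family of $\Delta_{R,S}$ vanishes on $E^3$ and $E^4$. On a basic type $PQ^2$
it takes the value $1$ if $\{P,Q^{++}\}=\{R,S\}$, and $0$ otherwise. Since
$g\ge3$, at least one of $R,S$ has genus $\ge2$, so the value $1$ does occur. The
families in the statement are therefore linearly independent.

Let $\xi$ be compatible. After subtracting multiples of $\xi_\Delta$ and $\xi_D$,
we may assume that $\xi(E^3)=\xi(E^4)=0$. For a type $P^2Q^2$ of shape $(4,1)$,
condition (C1) gives
\begin{equation}\label{eqn:22}
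\xi\bigl((P^+)^2Q^2\bigr)+\xi(P^2Q^+)=\xi(E^4)+\xi(E^3)=0.
\end{equation}
If $R$ and $S$ both have genus $\ge2$, the family of $\Delta_{R,S}$ takes the
value $1$ on both $R(S^{--})^2$ and $S(R^{--})^2$. By \eqref{eqn:22}, $\xi$ takes
the same value on these two types, namely $-\xi((R^-)^2(S^-)^2)$. So, after
subtracting a combination of the families of the $\Delta_{R,S}$, we may also
assume that $\xi$ vanishes on all basic types $PQ^2$. We show that now $\xi=0$.

\smallbreak

\emph{Two pieces.} A basic type $P^2Q^2$ or $PQ^3$ has $h_P+h_Q=g-2\ge1$. Hence
$\xi(P^2Q^2)=0$ by \eqref{eqn:22}. If $h_Q\ge1$, then (C1) for $P(Q^-)^3$ gives
$$\xi(PQ^3)+\xi(E^3)=\xi(E^4)+\xi(PQ^2).$$
If $h_P\ge1$, then (C0) for $(P^-)^2Q^3$ gives
$$\xi(PQ^3)+\xi\bigl((P^-)^2(Q^+)^2\bigr)=2\,\xi(E^4).$$
In either case $\xi(PQ^3)=0$. So $\xi$ vanishes on all basic types with at most
two pieces.

\smallbreak

\emph{Three pieces.} For $PQR^2$ of shape $(4,1)$, condition (C1) says that the
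sums
\begin{gather*}
\xi\bigl((P+Q)^2R^2\bigr)+\xi(PQR^+),\qquad
\xi\bigl(PQ(R^+)^2\bigr)+\xi\bigl((P+Q)R^2\bigr),\\
\xi\bigl((P+R)^3Q\bigr)+\xi\bigl(P(Q+R)^2\bigr)
\end{gather*}
are equal. The last one is zero, so $\xi(PQR^+)=\xi(PQ(R^+)^2)=0$. This covers
every basic type $PQR$, since its genera add up to $g-1$. It also covers the basic
types $PQR^2$ with $h_R\ge1$.

\smallbreak

\emph{The remaining types.} These have four legs and three or four pieces, and
some piece $P$ of positive genus carries a single leg. Replace $P$ by $(P^-)^2$
to get a type $\tau$ of shape $(5,0)$. Let $1,2$ be the legs on $P^-$, and let
$3,4$ be legs on two different other pieces. Then $\tau_{12}$ is the given type,
while $\tau_{34}$, $\tau_{13}$ and $\tau_{24}$ have fewer pieces. By (C0) and
induction on the number of pieces, $\xi(\tau_{12})=0$.
\end{proof}

\subsection{The Picard rank conjecture}

\begin{teo}\label{teo:main}
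Let $d\ge2$ and $g\ge0$.
\begin{itemize}
\item[1.] We have $h^1(Z_{d,g})=0$ and
$\Cl(Z_{d,g})\otimes\Q\simeq h^2(Z_{d,g})$. The latter space is spanned by $D$ and
the components of $\Delta$. These form a basis if $d\ge4$ and $g\ge3$.
\item[2.] $\Pic(\tH_{d,g})\otimes\Q=0$.
\item[3.] $\Pic(H_{d,g})\otimes\Q=0$.
\end{itemize}
\end{teo}

\begin{proof}
1. By Theorem \ref{teo:detection} and (N3), $h^1$ vanishes and the cycle map is
injective. It remains to prove the assertions on $h^2$.

For $d\ge4$ and $g\ge3$ they follow from Propositions \ref{pro:family} and
\ref{pro:classification}. For $d\ge3$ and $g\le2$ use Lemma \ref{lem:small}, and
for $d=2$ note that $Z_{2,g}=\Sym^n(\C)$. If $d=3$ and $g\ge3$, the basic types
are $E^3$ and three types $PQ^2$. The values computed at the beginning of the
proof of Proposition \ref{pro:classification} show that the families of
$\Delta,\Delta_1,\Delta_2,\Delta_3$ span all functions on these four types. We
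conclude by Proposition \ref{pro:family}.

\medbreak

2. The group $\Pic(\tH_{d,g})$ is a quotient of $\Cl(Z_{d,g})$ in which $D$ and
the components of $\Delta$ vanish.

\medbreak

3. Let $H^\dagger$ be the space of connected simply branched covers of degree $d$
and genus $g$ of a fixed $\PP^1$. It is finite and \'etale over the complement of
the discriminant in $\Sym^n(\PP^1)=\PP^n$. The covers unramified over $\infty$
form the open set $\tH_{d,g}/\s_d$, whose Picard group is torsion by part 2.

The complementary divisor parametrizes, up to conjugation, tuples in $X^{n-1}$
that generate $\s_d$ and have product $(1\,2)$. It is irreducible by Theorem
\ref{teo:clebsch}. It is also the pull-back of a hyperplane, whose class is
torsion on the complement of the discriminant. Hence $\Pic(H^\dagger)$ is torsion.

Finally, $H_{d,g}=H^\dagger/\mathrm{PGL}_2$. The group $\mathrm{PGL}_2$ is
connected and has no non-trivial characters, so a line bundle on $H^\dagger$ has
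at most one linearization \cite[Proposition 1.4]{GIT}. Therefore
$\Pic(H_{d,g})\to\Pic(H^\dagger)$ is injective.
\end{proof}

\begin{cor}
Let $d\ge4$ and $g\ge3$. Then $\Cl(Z_{d,g})$ has rank
$$d+2+(g+1)(2^{d-1}-d-1).$$
\end{cor}

\begin{proof}
Count the basis in Theorem \ref{teo:main}. Besides $D$ and $\Delta_0$, it has one
divisor for each of the $d$ partitions into two sets one of which is a singleton,
and $g+1$ divisors for every other partition into two sets.
\end{proof}

\section{Appendix: local models}

Here we prove Lemma \ref{lem:smooth} and complete the proof of Lemma
\ref{lem:theta}.

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
The stratum in \eqref{eqn:local} has codimension $\sum(m_i+k_i-1)$. So it suffices
to show that a component $Z$ of $N_{m,k}$, with $k\le1$, is rationally smooth if
its tuples are reduced or if $m+k\le4$. We check the hypothesis of (N1).

Let $k=0$. Then $Z$ is the product of the spaces attached to its blocks, since
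this product is normal, finite over $\Sym^m(\C)$ and birational to $Z$. A block
with $e$ sheets, $c$ poles and genus $\gamma$ has $e+c+2\gamma-2$ branch points.
This leaves the following cases.

\begin{itemize}
\item[(i)] $\gamma=0$ and $c=1$. This is the reduced case. Use the affine space of
polynomials $t=x^e+a_2x^{e-2}+\dots+a_e$.

\item[(ii)] $\gamma=0$ and $c=2$, with poles of orders $a$ and $b$. Use the
functions $t=F(u)+G(v)$ on the curves $uv=s$. Here $F$ and $G$ are monic of
degrees $a$ and $b$, and $G(0)=0$. The parameters $(F,G,s)$ form an affine space
of dimension $a+b$. The branch points are the eigenvalues of $t$ on the algebra
$\C[u,v]/(uv-s,\ uF'-vG')$, which has dimension $a+b$.

\item[(iii)] $e=2$. The space is $\Sym^m(\C)$, with the curves $y^2=q(t)$.

\item[(iv)] $e=3$, with four branch points. The cubes of the standard generators
of the braid group act trivially. The quotient by these cubes is the finite
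reflection group $G_{25}$ on $\C^3$, and $\C^3/G_{25}$ with its discriminant is
the space of centred quartic polynomials with its discriminant \cite{Co},
\cite{OS}. So the space is a finite image of $\C\times\C^3$.
\end{itemize}

In (i) and (ii) the branch map is homogeneous for positive weights. To see that it
is finite, it is enough to check that only the origin has all its branch points at
$0$. A connected cover branched only over $0$ has the form $t=(x-x_0)^e$. This
settles (i). In (ii) it forces $s=0$; then $F(0)=0$, and hence $F=u^a$ and
$G=v^b$. Numbering the sheets by the leading terms at the poles lifts these finite
maps to the required components, by Theorem \ref{teo:clebsch} and normality.

Now let $k=1$. Then every block has type (i), or has type (ii) or (iii) and at
most three sheets. In each of these families the total space of the curves is
smooth. Because of translations, it is also smooth over the $t$-line. If the
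marked pair meets two blocks, take the fibre product of the two total spaces over
the $t$-line.

Suppose instead that the pair lies in one block, and let $t_0$ be the marked
point. For $e=2$ the only additional datum is $t_0$. For $e=3$ the pair is
determined by the remaining point of the fibre, so we use the total space. For a
polynomial $F$ as in (i), we use the affine space of factorizations
$F-t_0=F_1F_2$, with $F_1$ and $F_2$ monic of degrees $2$ and $e-2$. In all cases
$Z$ is a finite image of a smooth variety.
\end{proof}

\begin{prop}\label{pro:nonzero}
The class of $\Delta_1$ is non-zero in $h^2(Z_{4,0})$ and in $h^2(Z_{3,1})$. The
class of $D$ is non-zero in $h^2(Z_{4,0})$.
\end{prop}

\begin{proof}
By Theorem \ref{teo:detection} and (N3), it suffices to show that no positive
multiple of these divisors is Cartier. Iterating $\nu$ gives a map $\phi$ from
$\C^3$ that places three nodes at prescribed points. For the nodes we choose the
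transpositions $(1\,2),(1\,3),(1\,4)$ in the case of $Z_{4,0}$, and
$(1\,2),(1\,2),(1\,3)$ in the case of $Z_{3,1}$.

Let $x\in\C^3$ lie outside the small diagonal. Then $\phi(x)$ has at least two
clusters. Each has trivial monodromy and joins sheet $1$ to another sheet. In a
nearby cover with a single node, deleting the node affects only one of these
clusters, so it cannot detach sheet $1$. Hence $\phi(x)\notin\Delta_1$. Each
cluster moves at most three sheets, so also $\phi(x)\notin D$.

On the other hand, the divisors in question contain the vertex $\phi(0)$. Their
preimages in $\C^3$ are thus non-empty and have codimension at least $2$. This is
impossible for the support of an effective Cartier divisor.
\end{proof}

\end{document}
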